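# The square-root law of demand: a dichotomy for the stability and complexity of exchange economies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify one inequality on individual demand that decides whether a family of utility functions produces well-behaved exchange economies. If it holds, excess demand is monotone in the square roots of prices. Tâtonnement then contracts the Hellinger distance whenever endowments are positive, and approximate equilibria can be computed in polynomial time for all endowments. If it fails, the family produces multiple equilibria and approximation is PPAD-hard. No smoothness or homotheticity is assumed. This answers the dichotomy question of Chen, Paparas and Yannakakis. We also prove uniqueness and global stability for additively separable utilities with relative risk aversion at most 2, for arbitrary endowments and any number of goods and traders.

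## 1. Introduction

When does tâtonnement find an equilibrium, and when can any efficient procedure find one? Goktas, Zhao and Greenwald [GZG] study the first question for homothetic Fisher markets, in terms of Hicksian elasticities. We drop both homotheticity and the Fisher assumption of fixed incomes, and obtain a necessary and sufficient condition.

### 1.1 Model

A utility $u:\mathbb R^k_+\to\mathbb R$ is *admissible* if it is continuous, quasi-concave and locally non-satiated. Let $\mathcal U$ be a family of admissible utilities. Following [CPY], we assume that $\mathcal U$ contains the one-good utility $u(x)=x$, so traders who want only one good are allowed.

A *$\mathcal U$-economy* has $n$ goods and finitely many traders. Trader $i$ has a nonzero endowment $w_i\in\mathbb R^n_+$ and a utility $u(x_{j_1}/b_1,\dots,x_{j_k}/b_k)$. Here $u\in\mathcal U$, the goods $j_l$ are distinct, and $b_l>0$. Each total supply $W_j=\sum_iw_{ij}$ is positive.

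Prices are strictly positive. Let $Z(p)$ be the set of aggregate excess demand vectors when trader $i$ has income $p\cdot w_i$. A price vector $p$ is

- an *equilibrium* if $0\in Z(p)$;
- an *$\varepsilon$-equilibrium* if some $z\in Z(p)$ has $z_j\le\varepsilon W_j$ for all $j$, as in [CPY];
- an *$\varepsilon$-solution* if some $\varepsilon$-equilibrium $\hat p$ has $|\log(p_j/\hat p_j)|\le\varepsilon$ for all $j$.

The last notion permits rounding when demand is discontinuous. If log-demands are $E$-Lipschitz in log-prices, an $\varepsilon/(4+4E)$-solution is an $\varepsilon$-equilibrium for $\varepsilon\le1$.

For the dynamics, choose units with $W_j=1$ and normalize $\sum_jp_j=1$. Tâtonnement is
$$\dot p_j=p_jz_j,\qquad z\in Z(p).\tag{T}$$
This is the continuous-time form of the entropic rule in [CCD, GZG]. Define the *endowment overlap*
$$\kappa=\sum_i\min_jw_{ij}\in[0,1].$$
It is positive if some trader owns a little of every good. Fisher markets have $\kappa=1$.

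### 1.2 Previous results

**Stability.** Tâtonnement converges under gross substitutes [ABH] but not in general [Sc]. A discrete version runs in polynomial time under weak gross substitutes (WGS) [CMV]. For complements, convergence rates are known in Fisher markets [CCD, GZG]. Other recent results assume a variational condition on aggregate demand [GCGG], or many goods and diversified preferences [Wa].

**Uniqueness.** For separable utilities and arbitrary endowments, the classical condition is relative risk aversion at most 1. The Mitjushin–Polterovich bound of 4 requires collinear endowments. See the survey [TW] for both. For two goods and $I$ types with a common HARA utility, Loi and Matta obtain the curvature bound $I/(I-1)$; see [LM].

**Complexity.** Codenotti, McCune, Penumatcha and Varadarajan [CMPV] gave a convex formulation and a uniqueness result for CES exchange economies with $-1\le\rho<0$. Jain and Varadarajan [JV] developed related convex programs. Chen, Paparas and Yannakakis [CPY] proved PPAD-hardness for CES with $\rho<-1$. They also proved it for every "non-monotone" family, provided linear utilities are added. Rubinstein [Ru] obtained constant inapproximability for non-monotone markets.

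The authors of [CPY] asked whether some property of a family separates polynomial-time solvability from hardness. They left open both the gap between WGS and non-monotonicity and the removal of the linear utilities.

### 1.3 New results

Let $D(p)$ be the set of maximizers of $u$ subject to $p\cdot x\le1$.

**Definition.** The utility $u$ obeys the *square-root law* if, for all $p,p'$ and all $x\in D(p)$, $x'\in D(p')$,
$$\sum_j\sqrt{p_jp'_j}\,(x_j+x'_j)\ge2.\tag{SL}$$

**Theorem 1 (dichotomy).**

**(A)** Suppose every member of $\mathcal U$ obeys (SL). Then the following hold in every $\mathcal U$-economy.

1. Any two trajectories of (T) satisfy
$$\big\|\sqrt{p(t)}-\sqrt{p'(t)}\big\|\le e^{-\kappa t/2}\big\|\sqrt{p(0)}-\sqrt{p'(0)}\big\|.$$
Hence, if $\kappa>0$, any equilibrium is unique and attracts all trajectories exponentially fast.
2. A discrete tâtonnement reaches an $\varepsilon$-solution, in its last iterate, after $\mathrm{poly}(n,1/\varepsilon)$ rounds.
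3. Given an oracle that approximates some element of $Z(p)$, an $\varepsilon$-solution can be computed in time $\mathrm{poly}(n,\log(1/\varepsilon))$.

**(B)** Suppose some member of $\mathcal U$ violates (SL).

1. Some $\mathcal U$-economy with strictly positive endowments has two non-proportional equilibria. In particular, none of its equilibria is globally attracting.
2. For some constant $\varepsilon_0>0$, finding an $(\varepsilon_0/n)$-solution is PPAD-hard, even in strongly connected $\mathcal U$-economies. So is finding $p$ such that some $z\in Z(p)$ has $|z_j|\le\varepsilon_0W_j$ for all $j$.

Strong connectivity is the condition used in [CPY] to guarantee that an equilibrium exists. Every WGS family falls under (A), and every non-monotone family falls under (B). Part (B) needs no added linear utilities.

**Theorem 2 (risk aversion at most 2).** Let trader $i$ have utility $\sum_{j=1}^nu_{ij}(x_j)$, where each $u_{ij}$ is $C^2$ on $(0,\infty)$ and
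$$u'_{ij}>0,\qquad u''_{ij}<0,\qquad u'_{ij}(0^+)=\infty,\qquad -\frac{x\,u''_{ij}(x)}{u'_{ij}(x)}\le2.$$
For arbitrary endowments, the equilibrium is unique and every trajectory of (T) converges to it.

The constant 2 is sharp, since CES economies with $\rho<-1$ can have several equilibria [Gj]. Utilities that equal $-\infty$ on the boundary are made admissible by exponentiating.

Throughout, $\|\cdot\|$ is the Euclidean norm and $\circ$ is the coordinatewise product. Functions of vectors act coordinatewise.

## 2. The square-root law

For admissible $u$, the correspondence $D$ is upper hemicontinuous with nonempty compact convex values, and $p\cdot x=1$ on $D(p)$. Put $q=\sqrt p$ and $G(q)=q\circ D(q^2)$. Then (SL) says exactly that
$$\langle G(q)-G(q'),q-q'\rangle\le0\tag{1}$$
for all selections. This is the ordinary law of demand, with prices $\sqrt{p_j}$ and quantities $\sqrt{p_j}\,x_j$.

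The law is preserved by rescaling goods and by adding unwanted goods. For demands $x,x'$ at incomes $m,m'$, it reads
$$\sum_j\sqrt{p_jp'_j}\,(x_j+x'_j)\ge2\sqrt{mm'}.\tag{2}$$

**Lemma 3.** Let $R$ be the set of prices at which $D$ is single-valued. Then $R$ has full measure. If (SL) holds for all $p,p'\in R$, it holds everywhere.

The first assertion is classical [MN]. We include its short proof.

*Proof.* We use the revealed-preference implication
$$x\in D(p),\quad x'\in D(p+h),\quad h\cdot x<0\quad\Longrightarrow\quad h\cdot x'<0.\tag{3}$$
Indeed, $(p+h)\cdot x<1$, so non-satiation gives $u(x')>u(x)$. Hence $p\cdot x'>1=(p+h)\cdot x'$.

If $D(p)$ contains two points, they are linearly independent. So for some rational $h$, the function $x\mapsto h\cdot x$ takes both signs on $D(p)$. For fixed $h$, the Borel set of such $p$ meets each line parallel to $h$ at most once, by (3). It is therefore null, and $R$ has full measure.

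Let $L(p)$ be the compact set of limits of $D(p_\nu)$ with $p_\nu\in R$ and $p_\nu\to p$. We claim that $D(p)\subseteq\operatorname{conv}L(p)$.

Otherwise, strictly separate some $x\in D(p)$ from $L(p)$. After subtracting a multiple of $p$ from the separating vector, we have $h\cdot x<0<h\cdot x'$ for all $x'\in L(p)$. Choose $p_\nu=p+h_\nu/\nu\in R$ with $h_\nu\to h$. By (3), $h_\nu\cdot D(p_\nu)<0$ for large $\nu$. A limit point $x'\in L(p)$ then has $h\cdot x'\le0$, a contradiction.

Finally, (SL) passes to limits and to convex combinations in $x$ and in $x'$. ∎

**Proposition 4.** The following utilities obey (SL).

(a) $\sum_ju_j(x_j)$, where each $u_j$ is concave and $C^2$ on $(0,\infty)$, with $u_j'>0$ and $-xu_j''/u_j'\le2$.

(b) Admissible utilities, homogeneous of degree one, whose unit expenditure function $e$ makes $\log e(q^2)$ concave in $q$. This includes every nested CES utility whose elasticities of substitution lie in $[\frac12,\infty]$.

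*Proof.* (a) Let $\lambda,\lambda'>0$ be the budget multipliers at $(p,m)$ and $(p',m')$. Put $g=\lambda p$ and $g'=\lambda'p'$. Then $g_j\ge u'_j(x_j)$, with equality if $x_j>0$, and likewise for $g'$. Expanding gives
$$\begin{aligned}&\sqrt{\lambda\lambda'}\Big[\sum_j\sqrt{p_jp'_j}(x_j+x'_j)-2\sqrt{mm'}\Big]\\&\quad=\sum_j\Big(\sqrt{g'_j}-\sqrt{g_j}\Big)\Big(\sqrt{g_j}\,x_j-\sqrt{g'_j}\,x'_j\Big)+\big(\sqrt{\lambda m}-\sqrt{\lambda'm'}\big)^2.\end{aligned}\tag{4}$$

Each summand on the right is nonnegative. By symmetry, suppose $g_j>g'_j$. The case $x_j=0$ is immediate. Otherwise concavity gives $x'_j>x_j$. The risk-aversion bound says that $x^2u_j'(x)$ is nondecreasing, so $g_jx_j^2\le g'_jx_j'^2$.

(b) On $R$, Shephard's lemma gives $D(p)=\nabla e(p)/e(p)$. Thus $G(q)=\nabla_q\frac12\log e(q^2)$. Concavity gives (1) on $R$, and Lemma 3 extends it.

For nested CES, $\sqrt{e(q^2)}$ is a composition of scaled weighted power means with exponents $2(1-\sigma)\le1$, where $\sigma$ is the elasticity of the nest. These means are concave and nondecreasing. So the composition and its logarithm are concave. ∎

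**Differential form.** Let $s(\xi)=e^\xi\circ D(e^\xi)$ be the spending shares at log-prices $\xi$. Then $G_j(q)=s_j(2\log q)/q_j$. If $s$ is $C^1$ with Jacobian $H$, differentiation gives
$$v^{\mathsf T}\nabla G(q)\,v=2y^{\mathsf T}Hy-\sum_js_jy_j^2,\qquad y=v/q.\tag{5}$$

For homothetic preferences with Hicksian elasticities $\epsilon_{jl}$, we have $H_{jl}=s_j(\delta_{jl}+\epsilon_{jl}-s_l)$. The form $y^{\mathsf T}Hy$ is then unchanged by adding a constant to $y$. So (SL) becomes
$$-\sum_{j,l}s_j\epsilon_{jl}y_jy_l\ \ge\ \tfrac12\operatorname{Var}_s(y)\qquad\text{for all }y.$$
For CES, the left side is $\sigma\operatorname{Var}_s(y)$. The analysis in [GZG] uses an upper bound on Hicksian elasticity. When incomes depend on prices, stability is decided by this lower bound.

## 3. Economies that obey the law

In this section $W_j=1$ and all traders obey (SL). Define $F(q)=q\circ Z(q^2)$.

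**Lemma 5.** For all $q,q'>0$ and all selections,
$$\langle F(q)-F(q'),q-q'\rangle\le0.$$
If $\|q\|=\|q'\|=1$, the right side can be replaced by $-\kappa\|q-q'\|^2$.

*Proof.* Walras' law gives $\langle F(q),q\rangle=0$. Write $m_i=\sum_jw_{ij}q_j^2$, and define $m_i'$ similarly. Then
$$\begin{aligned}-\langle F(q)-F(q'),q-q'\rangle&=\sum_{i,j}q_jq'_j(x_{ij}+x'_{ij}-2w_{ij})\\&=\sum_i\Big[\sum_jq_jq'_j(x_{ij}+x'_{ij})-2\sqrt{m_im'_i}\Big]\\&\quad+2\sum_i\Big[\sqrt{m_im'_i}-\sum_jw_{ij}q_jq'_j\Big].\end{aligned}\tag{6}$$
The first brackets are nonnegative by (2), and the second by Cauchy–Schwarz.

For unit vectors, put $\kappa_i=\min_jw_{ij}$. Then $m_i=\kappa_i+\sum_j(w_{ij}-\kappa_i)q_j^2$, so Cauchy–Schwarz gives
$$\sqrt{m_im'_i}\ge\kappa_i+\sum_j(w_{ij}-\kappa_i)q_jq'_j.$$
The last line of (6) is therefore at least $2\kappa(1-\langle q,q'\rangle)=\kappa\|q-q'\|^2$. ∎

A non-monotone market in the sense of [CPY] has a price at which $z_1\ge0$ and $\partial z_1/\partial p_1>0$. There $\partial F_1/\partial q_1>0$. By Lemma 5, every non-monotone family violates (SL).

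### 3.1 Continuous time

*Proof of Theorem 1(A1).* Along (T), $\sum_jp_j$ is constant and $\dot p_j\ge-p_j$. Prices therefore stay positive. The standard existence theorem for upper hemicontinuous, convex-valued differential inclusions gives solutions for all time.

In square-root coordinates, (T) is $\dot q\in\frac12F(q)$. Lemma 5 gives
$$\tfrac{d}{dt}\|q-q'\|^2\le-\kappa\|q-q'\|^2.$$
An equilibrium is a constant trajectory, which gives the last assertion. ∎

Convergence needs some hypothesis such as $\kappa>0$. Let trader $i\in\mathbb Z_3$ own good $i$ and have utility $x_i-1/(4x_{i+1})$. These utilities obey (SL). Near equal prices, (T) becomes the rotation $\dot q_i=(q_{i-1}-q_{i+1})/4$.

*Proof of Theorem 2.* An equilibrium $p^*\gg0$ exists by the standard theorem for excess demand functions that blow up at the boundary [MWG, §17.C]. Its consumption bundles are strictly positive.

Along a trajectory, $\frac d{dt}\|q-q^*\|^2=-\Gamma$, where $\Gamma\ge0$ is expression (6) with $q'=q^*$. Hence there is a sequence of times along which $\Gamma\to0$ and $p\to\bar p$, for some $\bar p$ in the closed simplex. Along this sequence every bracket in (6) tends to zero. Since $\|q-q^*\|$ is nonincreasing, it suffices to show that $\bar p=p^*$.

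Put $r_j=\bar p_j/p_j^*$ and $\bar r=\max_jr_j>0$. Fix a trader who owns a good with $r_j=\bar r$, and drop her index. Her second bracket vanishes in the limit. Equality in Cauchy–Schwarz then makes $r_j$ constant on the goods she owns, so $m\to\bar rm^*$.

Apply (4) to her first bracket. The last term of (4), divided by $\sqrt{\lambda\lambda^*}$, equals
$$\sqrt{mm^*}\,(a^{1/4}-a^{-1/4})^2,\qquad a=\frac{\lambda m}{\lambda^*m^*}.$$
Thus $\lambda m\to\lambda^*m^*$. It follows that $\lambda\to\lambda^*/\bar r$ and $g_j\to g_j^*r_j/\bar r$.

If $r_j=\bar r$, strict concavity gives $x_j\to x_j^*$. If $r_j<\bar r$, the $j$th summand of (4) forces $\sqrt{g_j}\,x_j\to\sqrt{g_j^*}\,x_j^*$. In both cases $g_jx_j\to g_j^*x_j^*\sqrt{r_j/\bar r}$. Summing over $j$,
$$\sum_jg_j^*x_j^*\sqrt{r_j/\bar r}=\lim\lambda m=\sum_jg_j^*x_j^*.$$
All $g_j^*x_j^*$ are positive, so every $r_j$ equals $\bar r$. Hence $\bar p=p^*$. Uniqueness follows because a second equilibrium would be a constant trajectory. ∎

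### 3.2 Discrete time

Consider the rule $p_j^{t+1}=p_j^t(1+\eta z_j^t)$, with arbitrary $z^t\in Z(p^t)$. It preserves $\sum_jp_j=1$. The next theorem allows discontinuous demand.

**Theorem 6.** Suppose $\kappa>0$ and $p^*$ is an equilibrium. Let $0<\delta\le\frac12\min_j\sqrt{p_j^*}$, and set
$$B=\frac{48n}{\kappa\delta^2},\qquad0<\eta\le\frac{\kappa\delta^2}{2B^2},\qquad\ell_0=\log\frac1{\min_jp_j^0}.$$
Then $\|\sqrt{p^t}-\sqrt{p^*}\|\le\delta$ for every $t>\eta^{-1}\big(8/(\kappa\delta^2)+\ell_0/2\big)$.

*Proof.* Let $h_t=\|q^t-q^*\|^2=2-2\langle q^t,q^*\rangle$. For $x\ge-1$ we have $\sqrt{1+x}\ge1+x/2-x^2/2$. With Lemma 5, this gives
$$h_{t+1}\le(1-\eta\kappa)h_t+\eta^2\|z^t\|_\infty^2.\tag{7}$$
Since $z_j^t\ge-1$, we also always have $h_{t+1}\le h_t+2\eta$.

Call round $t$ *calm* if $\|z^t\|_\infty\le B$. If $h_t\le\delta^2$, then $p_j^t\ge\delta^2$, so $z_j^t\le1/p_j^t\le B$. The round is calm, and (7) gives $h_{t+1}\le\delta^2$. It remains to bound the time of first entry.

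Suppose $h_t>\delta^2$ for all $t<T$. By (7), each calm round before $T$ decreases $h_t$ by at least $\eta\kappa\delta^2/2$. Let $N_j$ count the rounds before $T$ with $z_j^t>B$. Using $\log(1-\eta)\ge-2\eta$ and $\log(1+\eta B)\ge\eta B/2$,
$$0\ge\log p_j^T\ge-\ell_0-2\eta T+N_j\eta B/2.$$
So at most $N'=n(2\ell_0+4\eta T)/(\eta B)$ rounds are not calm. Therefore
$$0\le h_T\le2-\frac{T\eta\kappa\delta^2}2+3\eta N'=2+\frac{\kappa\delta^2\ell_0}8-\frac{T\eta\kappa\delta^2}4.$$
This gives the stated bound. ∎

Suppose also that $\|z(p)\|_\infty\le E\|q-q^*\|$ in the $\delta$-ball and that $\eta\le\kappa/(2E^2)$. Then (7) gives geometric convergence after entry, with factor $1-\eta\kappa/2$.

*Proof of Theorem 1(A2).* Let $0<\varepsilon\le1$. As in [CMV], add a Cobb–Douglas trader with equal weights who owns $\varepsilon$ of each good. She obeys (SL) by Proposition 4. On the simplex, excess demand becomes
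$$z_j+\varepsilon\Big(\frac1{np_j}-1\Big).$$
After renormalizing supplies, the overlap is at least $\varepsilon/2$.

Apply Kakutani's theorem to
$$p\mapsto\frac{p\circ(Z(p)+\mathbf1)+(\varepsilon/n)\mathbf1}{1+\varepsilon}$$
on the part of the simplex where all $p_j\ge\varepsilon/(2n)$. A fixed point $\hat p$ is an equilibrium of the enlarged economy. It is therefore an $\varepsilon$-equilibrium of the original one.

Put $\delta=\varepsilon^2/(8n)$, so that $\delta\le\frac\varepsilon4\min_j\hat q_j$. Then
$$\|q-\hat q\|\le\delta\quad\Longrightarrow\quad q^2\text{ is an }\varepsilon\text{-solution}.\tag{8}$$
Apply Theorem 6 to the enlarged economy, starting from uniform prices and using the largest permitted step size. ∎

### 3.3 A polynomial-time algorithm

*Proof of Theorem 1(A3).* We use the ellipsoid method with an accuracy certificate, in the spirit of [NOR]. Keep $\hat q$ and $\delta$ as above. On $Q=[\varepsilon/(2n),1]^n$, define
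$$F_\varepsilon(q)=F(q)+\varepsilon\Big(\frac1{nq}-q\Big).$$
We have $\hat q\in Q$ and $0\in F_\varepsilon(\hat q)$. Lemma 5 gives
$$\langle F_\varepsilon(q),\hat q-q\rangle\ge\varepsilon\|\hat q-q\|^2.\tag{9}$$
On $Q$ we have $|p_jz_j|\le\sum_lp_l\le n$, so $\|F_\varepsilon\|\le5n^3/\varepsilon$. Put $M=6n^3/\varepsilon$ and $\nu=\varepsilon\delta^2/2$.

Run the ellipsoid method from a ball containing $Q$. At a center outside $Q$, cut with a facet of $Q$. At a center $q^t\in Q$, obtain $g_t$ within $\nu/n$ of an element of $F_\varepsilon(q^t)$, and keep the half-space $\langle g_t,q-q^t\rangle\ge0$. Stop if $g_t=0$, or when the volume falls below $(\nu/(Mn))^n$. This takes $O(n^2\log(2n/\varepsilon))$ steps, with polynomial precision [GLS].

Taking the maximum over the queried centers, define
$$\varphi(q)=\max_t\big[\varepsilon\|q-q^t\|^2-\langle g_t,q-q^t\rangle\big].$$
By (9), $\varphi(\hat q)\le\nu$.

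Also $\varphi\ge-\nu$ on $Q$. This is clear if some $g_t=0$. Otherwise, if $\varphi(q)<-\nu$, a subcube of $Q$ of side $\nu/(Mn)$ containing $q$ would survive every cut. That contradicts the volume bound.

Minimizing $\varphi$ on $Q$ is a convex quadratic program, because $\varphi-\varepsilon\|q\|^2$ is a maximum of affine functions. It can be solved in polynomial time [KTK]. By strong convexity, the minimizer $\bar q$ satisfies
$$\varepsilon\|\bar q-\hat q\|^2\le\varphi(\hat q)-\varphi(\bar q)\le2\nu=\varepsilon\delta^2.$$
Now apply (8). ∎

## 4. Every violation creates instability

For the rest of the paper, fix $u\in\mathcal U$ that violates (SL). Supplies are no longer normalized. The *value excess demand* of a group of traders is $p\circ z$, where $z$ is their excess demand.

**Lemma 7 (the ring).** There are an integer $N$ and a real-analytic map $f:\mathbb R^N_{++}\to\mathbb R^N$ with the following properties.

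- **(R1)** $\sum_jf_j(p)=0$ and $f_j(p)\ge-2p_j$.
- **(R2)** $f(\mathbf1)=0$. The Jacobian $J$ of $f$ at $\mathbf1$ is symmetric, has a positive eigenvalue, and has a negative off-diagonal entry.
- **(R3)** Given a compact set of prices and an accuracy, some finite group of $u$-traders with rational data has all its value excess demands within that accuracy of $f$ on that set. The group owns two units of each good, so its value excess demands satisfy (R1) at all prices.

*Proof.* **Smoothing.** We average over rescaled copies of $u$, a device from demand aggregation theory [Gr]. Let $S(\xi)=e^\xi\circ D(e^\xi)$. By Lemma 3, $S$ is single-valued almost everywhere, and (1) fails at two points where it is single-valued.

Convolve $S$ with a Gaussian of small variance. The result is real-analytic and takes values in the simplex. By upper hemicontinuity, it converges to $S$ at those two points as the variance tends to zero. So for small variance it still violates (1).

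By the mean value theorem, expression (5) for the smoothed shares is positive at some point and in some direction. Translate that point to the origin. We obtain $\bar s(\xi)=\int S(\xi+\beta)\,\mu(d\beta)$, with $\mu$ Gaussian, and a vector $y\in\mathbb R^k$ such that
$$2y^{\mathsf T}Hy-\sum_js_jy_j^2>0,\qquad s=\bar s(0),\quad H=\nabla\bar s(0).\tag{10}$$
Condition (10) is open and homogeneous in $y$. So we may take the $y_j$ to be distinct integers.

**The ring.** Let the goods be $\mathbb Z_N$, with $N>2\max_j|y_j|$. For each good $\ell$ and each sign $\pm$, introduce an idealized trader. She owns one unit of good $\ell$ and spends $p_\ell\,\bar s_j(\xi)$ on good $\ell\pm y_j$, where
$$\xi=\big(\log(p_{\ell\pm y_l}/p_\ell)\big)_{l\le k}.$$

Let $f$ be the total value excess demand of these traders. It is analytic and satisfies (R1), and $f(\mathbf1)=0$. It commutes with the rotations and reflections of $\mathbb Z_N$, so $J$ is a symmetric circulant matrix.

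Put $\omega=2\pi/N$. The eigenvalue of $J$ on $(e^{\mathrm i\omega\ell})_\ell$ is
$$2\operatorname{Re}\sum_je^{-\mathrm i\omega y_j}\Big[s_j+\sum_lH_{jl}(e^{\mathrm i\omega y_l}-1)\Big]-2.$$
Since $\sum_js_j=1$ and $\sum_jH_{jl}=0$, this equals
$$\begin{aligned}&2\sum_js_j(\cos\omega y_j-1)+2\operatorname{Re}\sum_{j,l}H_{jl}(e^{-\mathrm i\omega y_j}-1)(e^{\mathrm i\omega y_l}-1)\\&\qquad=\omega^2\Big(2y^{\mathsf T}Hy-\sum_js_jy_j^2\Big)+O(\omega^3).\end{aligned}$$
By (10), it is positive for large $N$.

Homogeneity gives $J\mathbf1=0$. If all off-diagonal entries were nonnegative, $-J$ would be a graph Laplacian, and $J$ would have no positive eigenvalue. This proves (R2).

**Finite approximation.** Choose uniform measures $\mu_M$ on $M$ points $\beta$, each with $e^\beta$ rational, that converge weakly to $\mu$. Replace each idealized trader by $M$ actual traders. The one indexed by $\beta$ owns $1/M$ of good $\ell$ and applies $u$ to the goods $\ell\pm y_j$, with scalings $b=e^\beta/M$. Their total spending lies in
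$$p_\ell\cdot\frac1M\sum_\beta S(\xi+\beta).$$

The functions $\max S_j$ and $\min S_j$ are bounded and agree almost everywhere. The first is upper semicontinuous and the second is lower semicontinuous. By the portmanteau theorem, if $\xi_M\to\xi$, every selection from $\frac1M\sum_\beta S(\xi_M+\beta)$ tends to $\bar s(\xi)$. The convergence is therefore uniform on compact sets, which proves (R3). ∎

By (R2) and (R3), in some $\mathcal U$-economy raising one price lowers the demand for another good. Hence every WGS family obeys (SL).

Now add a good called *money* and normalize its price to 1. A *link* $(c,d)$ at good $j$ consists of two traders. One owns $c$ units of money and wants only good $j$. The other owns $d$ units of good $j$ and wants only money. The link adds $c-dp_j$ to the value excess demand for good $j$.

*Proof of Theorem 1(B1).* First we find $d>0$ with $\det(\operatorname{diag}d-J)<0$. Start from a generic small $d$, and raise its coordinates one at a time to generic large values. The number of negative eigenvalues of $\operatorname{diag}d-J$ goes from at least one to zero. Each step has rank one, so this number changes by at most one. At some step it is exactly one.

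Put the link $(d_j,d_j)$ at each good of the ring. Equilibria of this idealized economy are the zeros of $\Psi_1$, where
$$\Psi_\tau(p)=d\circ(p-\mathbf1)-\tau f(p).$$
For $\tau\in[0,1]$, (R1) shows that every zero of $\Psi_\tau$ satisfies $p_j\ge d_j/(d_j+2)$ and $\sum_jd_jp_j=\sum_jd_j$.

So $\Psi_1$ has degree $1$ on a large open box $\Omega$ whose closure lies in $\mathbb R^N_{++}$. It has degree $-1$ on a small ball $\Omega'$ around $\mathbf1$. It therefore has degree $2$ on $\Omega\setminus\overline{\Omega'}$.

Replace the ring by the finite group of (R3), and give every trader the same tiny additional amount of every good. The $M$ traders who replace one idealized trader still have equal incomes. The extra endowment thus only perturbs their common income and their common argument $\xi$. So the value excess demand can be made uniformly as close to $-\Psi_1$ on $\overline\Omega$ as we wish.

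This correspondence is upper hemicontinuous and convex-valued. By Cellina's theorem [Ce], there are continuous maps whose graphs lie arbitrarily close to its graph. These maps have nonzero degree on both regions. Passing to the limit gives a zero in each region. The money market clears by Walras' law, so we have two non-proportional equilibria. ∎

## 5. Every violation gives PPAD-hardness

The ring is understood only near $\mathbf1$, but a reduction must control all equilibria. We obtain this control by taking a smallest subsystem in which uniqueness or nondegeneracy fails. All constants in this section depend only on $u$.

### 5.1 An amplifier and an inverter

A *cell* consists of

- a set $A\subseteq\mathbb Z_N$ of *free* goods, with parameters $c_j,d_j>0$ for $j\in A$;
- *pinned* prices $\pi_j>0$ for $j\notin A$.

A *state* of the cell is a vector $p>0$ with
$$p_j=\pi_j\quad(j\notin A),\qquad f_j(p)+c_j-d_jp_j=0\quad(j\in A).$$
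We will designate a free input good and a free output good, possibly the same. *Input $t$* means that $t$ is added to $c_j$ at the input good.

**Lemma 8.** There are two cells and a number $t_0\in(0,1)$, smaller than all their $c_j$, such that each cell has a unique state for every input $|t|\le t_0$. This state is continuous in $t$, and the outputs are as follows.

- **Amplifier.** The output price is $V^*+r(t)$, where $r$ is strictly increasing and $r(0)=0$. The ratio $t/r(t)$ tends to $0$ as $t\to0$, and it is strictly increasing in $|t|$ on each side of $0$.
- **Inverter.** The output price is $1+\iota(t)$, where $\iota$ is strictly decreasing and $\iota(0)=0$.

*Proof.* **Amplifier.** Call a cell *regular* if it has exactly one state and the Jacobian of its equations in the free prices is nonsingular there. Cells with $A=\emptyset$ are regular. The cell with $A=\mathbb Z_N$ and all $c_j,d_j$ equal to a positive eigenvalue of $J$ is not regular.

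Take a non-regular cell with $|A|$ minimal, and choose $o\in A$. Pinning $o$ at any price $V>0$ gives a regular cell. By uniqueness and the implicit function theorem, its state $p(V)$ is real-analytic in $V$. Define
$$\psi(V)=f_o(p(V))+c_o-d_oV.$$
The states of the original cell correspond to the zeros of $\psi$. By the Schur complement formula, the Jacobian at such a state is singular exactly when $\psi'=0$.

Property (R1) gives
$$c_o-(d_o+2)V\ \le\ \psi(V)\ \le\ \sum_{j\in A}c_j+2\sum_{j\notin A}\pi_j-d_oV.$$
So $\psi$ has a smallest zero $a>0$ and a largest zero $b$. It is positive on $(0,a)$ and negative on $(b,\infty)$.

Since the cell is not regular, either $a<b$ or $\psi'(a)=0$. In both cases $\max_{[a,b]}\psi'\ge0$. Let $V^*$ attain this maximum. Let $\mathcal L$ be the tangent line to $\psi$ at $V^*$, and put $\chi=\psi-\mathcal L$.

On $[a,b]$, the function $\chi$ is nonincreasing and vanishes at $V^*$. Hence $\mathcal L(a)\le0\le\mathcal L(b)$. Since $\mathcal L$ is nondecreasing, we get $\mathcal L(0)\le0$. We also get $\chi>0$ on $(0,a)$ and $\chi<0$ on $(b,\infty)$.

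As $\chi$ is analytic and not identically zero, it vanishes on no interval. So $V^*$ is its only zero, it changes sign there, and $\chi'(V^*)=0$. Thus
$$-\chi(V^*+x)=c_*x^h(1+O(x)),\qquad c_*>0,\quad h\ge3\text{ odd}.\tag{11}$$

Replace $(c_o,d_o)$ by $\big(c_o-\mathcal L(0),\ d_o+\psi'(V^*)\big)$. Both parameters remain positive. Use $o$ as both input and output. The states with input $t$ now correspond to the solutions of $\chi(V)+t=0$.

Outside any neighborhood of $V^*$, the function $|\chi|$ is bounded away from zero. So for small $t$ there is exactly one solution, given by inverting the analytic expansion (11). The stated properties of $r$ follow.

**Inverter.** By (R2), choose $j\ne l$ with $J_{lj}<0$. Let all goods be free, with all parameters equal to a large number $g$. Use $j$ as input and $l$ as output.

For $|t|\le1$, (R1) shows that in every state all prices are at least $(g-1)/(g+2)$ and their sum is $N+t/g$. For large $g$, all states therefore lie in the ball of radius $1/2$ around $\mathbf1$. On this ball $p\mapsto gp-f(p)$ is injective for large $g$, so the state is unique.

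The implicit function theorem gives existence for small $t$, and
$$\iota'(0)=\big[(gI-J)^{-1}\big]_{lj}=J_{lj}/g^2+O(g^{-3})<0.\qquad∎$$

### 5.2 Realizing cells with finitely many traders

A *$K$-realization* of a cell has $N$ goods and the following traders:

- a group from (R3), with accuracy $1/K$ on $[1/K,K]^N$;
- at each free good, a link with parameters within $1/K$ of $(c_j,d_j)$;
- at each pinned good, a link with parameters within $1/K$ of $(K\pi_j,K)$.

A *near-state* with input $t$ is a price vector at which some choice of optimal bundles makes all $N$ excess demands at most $1/K$ in absolute value.

**Lemma 9.** For the two cells of Lemma 8, there is a constant $C\ge1$ with the following properties.

(i) For all large $K$, every free price in a state or near-state with input $t$ is at most $C(1+\max(t,0))$.

(ii) As $K\to\infty$, near-states with input $t$ converge to the state with input $t$, uniformly for $|t|\le t_0$.

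*Proof.* Absorb each excess demand into the corresponding $d_j$. A near-state then satisfies
$$\hat f_j+c'_j+t\,\mathbf 1_{\{j=\text{input}\}}=d'_jp_j\tag{12}$$
for all $j$. Here $c'_j,d'_j$ are within $2/K$ of their nominal values, and the group's value excess demand $\hat f$ satisfies (R1).

At a pinned good, $\hat f_j<0$ implies $p_j<c'_j/d'_j$. So (R1) gives $\hat f_j\ge-3\pi_j$ for large $K$. Summing (12) over the free goods gives
$$\sum_{j\in A}d'_jp_j\le\sum_{j\in A}c'_j+t+3\sum_{j\notin A}\pi_j.$$
The same summation applies to exact states. This proves (i).

Now let $|t|\le t_0$. By (12), (R1) and $t_0<c_j$, the free prices are also bounded away from zero. All the $\hat f_j$ are bounded below and they sum to zero, so they are bounded. Then (12) forces $p_j\to\pi_j$ at each pinned good.

Thus the near-states lie in a fixed compact subset of $\mathbb R^N_{++}$. By (R3), any limit of near-states with inputs tending to $t$ is a state with input $t$. Uniqueness and continuity in Lemma 8 give (ii). ∎

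### 5.3 Wiring

Put $\Lambda=2C$. Fix a rational $\gamma>0$ with $2\gamma\Lambda\le t_0$, and with $3\gamma\le d_j$ at both output goods.

Take realizations on disjoint sets of goods, all sharing one money good. To run a *wire* from one cell to another, add a trader who owns $\gamma$ units of the first cell's output good and wants only the second cell's input good. Reduce $d$ at that output good by $\gamma$. The equations of the first cell are then unchanged.

Each cell will have at most two incoming and two outgoing wires. Each cell also has an *offset* $\theta\in[0,2\Lambda]$, implemented by reducing $c$ at its input good by $\gamma\theta$. Its input is therefore
$$t=\gamma\Big(\sum V_{\rm in}-\theta\Big),$$
where the sum is over the output prices of its predecessors.

For large $K$, all link parameters stay positive. The tolerance $1/K$ lets us choose their final values to be rational.

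Suppose every non-money good has excess demand at most $1/K$ in absolute value. Then every cell is in a near-state. By Lemma 9(i), the largest output price satisfies
$$V_{\max}\le C(1+2\gamma V_{\max})\le C+V_{\max}/2.$$
So all outputs lie in $[0,\Lambda]$, and all inputs satisfy $|t|\le t_0$. Lemma 9(ii) therefore applies to every cell, whatever the size of the network.

### 5.4 Threshold gates

An ideal amplifier with offset $V^*$ computes
$$\Phi(V)=V^*+r\big(\gamma(V-V^*)\big).$$
This is a continuous increasing map from $[0,\Lambda]$ into $(0,\Lambda)$. By Lemma 8, the fixed point $V^*$ is repelling, and there is exactly one other fixed point on each side of it. Call these $V_-<V^*<V_+$.

The iterates of $\Phi$ converge to $V_+$ uniformly on compact subsets of $(V^*,\Lambda]$. They converge to $V_-$ uniformly on compact subsets of $[0,V^*)$. Put $\Delta=V_+-V_-$, and define the *signal* of an output price $V$ to be $X=(V-V_-)/\Delta$.

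For $\alpha\in\{0.3,0.5,0.7\}$, the gate $T_\alpha$ with $k\in\{1,2\}$ incoming wires is the following chain:

1. an inverter with offset $kV_-+\alpha\Delta$;
2. an amplifier with offset $1$;
3. $L$ amplifiers with offset $V^*$.

Let $\Sigma$ be the sum of the incoming signals. The ideal output of the chain is
$$\Phi^L\Big(V^*+r\big(\gamma\,\iota(\gamma\Delta(\Sigma-\alpha))\big)\Big).$$
If $\Sigma\le\alpha-0.1$, the argument of $\Phi^L$ exceeds $V^*$ by a fixed margin. If $\Sigma\ge\alpha+0.1$, it is below $V^*$ by a fixed margin.

Choose $L$ large. Then choose $K$ large, using Lemma 9(ii) and uniform continuity along the chain. The actual output signal $X$ then satisfies
$$\begin{gathered}-0.05\le X\le1.05\quad\text{always},\\ \Sigma\le\alpha-0.1\ \Rightarrow\ X\ge0.95,\qquad\quad\Sigma\ge\alpha+0.1\ \Rightarrow\ X\le0.05.\end{gathered}\tag{13}$$

### 5.5 The reduction

An instance of PURE-CIRCUIT is a set of nodes and gates, in which each node is the output of exactly one gate. A solution assigns a value in $\{0,1,\bot\}$ to every node, subject to two kinds of constraint.

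- **NOR** has two inputs and one output. If both inputs are 0, the output is 1. If some input is 1, the output is 0.
- **PURIFY** has one input and two outputs. At least one output is in $\{0,1\}$. If the input is in $\{0,1\}$, both outputs equal it.

This problem is PPAD-complete [DFHM]. We may assume that each node is an input of at most one gate. To arrange this, route repeated uses of a node through a tree of PURIFY gates. A solution of the new instance restricts to a solution of the old one.

*Proof of Theorem 1(B2).* Implement NOR by a two-input $T_{0.5}$. Implement PURIFY by feeding its input to a $T_{0.3}$ and a $T_{0.7}$, each followed by a one-input $T_{0.5}$.

The economy consists of copies of finitely many fixed rational gadgets, so it can be built in polynomial time. It is strongly connected, because each good is linked to money in both directions.

**Accuracy.** Consider an $\varepsilon$-equilibrium with $\varepsilon\le1$. Each non-money supply is $O(1)$, the money supply is $O(n)$, and all link parameters are bounded below by a positive constant.

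The link at good $j$ demands $c_j/p_j$ units of it, and this is at most $2W_j$. So $p_j=\Omega(1)$. The links together demand $\sum_jd_jp_j$ units of money, so $\sum_jp_j=O(n)$. Walras' law now gives
$$p_jz_j\ge-\varepsilon\,p\cdot W\ge-O(\varepsilon n).$$
Hence, for $\varepsilon=\varepsilon_0/n$ with $\varepsilon_0$ small, every non-money good has $|z_j|\le1/K$. Under the two-sided condition $|z_j|\le\varepsilon_0W_j$, the same bound is immediate. In both cases (13) holds at every gate.

**Decoding.** Output prices are at most $\Lambda$. So for small $\varepsilon_0$, an $\varepsilon$-solution gives estimates $X'$ within $0.05$ of the signals $X$ of an $\varepsilon$-equilibrium.

Assign a node 0 if $X'\le0.1$, assign it 1 if $X'\ge0.9$, and assign it $\bot$ otherwise. A node assigned 0 has $X\le0.15$, and a node assigned 1 has $X\ge0.85$. Conversely, $X\le0.05$ decodes to 0 and $X\ge0.95$ decodes to 1.

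At a NOR gate, two inputs equal to 0 give $\Sigma\le0.3$, so the output is 1. An input equal to 1 gives $\Sigma\ge0.85-0.05=0.8$, so the output is 0.

At a PURIFY gate, an input in $\{0,1\}$ lies on the same side of both thresholds, with margin at least $0.1$. Both outputs then copy it. Any input signal is at distance at least $0.1$ from one of the two thresholds, so at least one output is in $\{0,1\}$.

The assignment solves the PURE-CIRCUIT instance. ∎
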